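\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Probability distribution of the order parameter for the critical 3D Ising model:\\ an asymptotically exact formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the distribution $P(M)$ of the magnetization of the critical three-dimensional Ising model in a periodic cube. Starting from recently proved zero-field estimates, we prove a formula that expresses $P(M)$ through the bulk equation of state and the finite-size part of the free energy. It has no fitted parameters, and its relative error tends to zero in the tails, uniformly in the lattice size. In the central region we determine $P(M)$ up to constant factors. If $P(M)$ has a scaling limit, the formula gives the conjectured tail $M^{(\delta-1)/2}\exp(-{\rm const}\cdot M^{\delta+1})$, with its amplitude and corrections. The main step is a proof that, in a field $h$ producing magnetization $m$, the influence of a boundary decays exponentially on the scale $(hm)^{-1/3}$.
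\end{abstract}

\maketitle

We address the following question. Put the three-dimensional (3D) Ising model, at its critical temperature and in zero field, in a cube with periodic boundary conditions. The magnetization per spin $M$ then has a distribution $P(M)$ that is expected to approach a universal shape as the cube grows \cite{Binder}. What is this function? It serves as a template for locating critical points in simulations of fluids and gauge theories, so one would like a formula whose error is under control.

Most of what is known comes from Monte Carlo studies, beginning with Refs.~\cite{Binder,HW}. Tsypin and Bl\"ote \cite{TB} found that
\begin{equation}\label{fit}
P(M)\propto\exp\Bigl\{-\Bigl(\frac{M^2}{M_0^2}-1\Bigr)^2\Bigl(0.158\,\frac{M^2}{M_0^2}+0.776\Bigr)\Bigr\}
\end{equation}
reproduces their data to $2\cdot10^{-3}$ of the peak height, and noted that it must fail in the far tails. Xu, Ferrenberg and Landau \cite{XFL} refined the fit by adding a term to the polynomial. Renormalization-group calculations \cite{BRD,Sahu} give further approximations.

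For the tails one expects \cite{Tsypin,Bruce}
\begin{equation}\label{conj}
P(M)\propto M^{(\delta-1)/2}\exp\{-{\rm const}\cdot M^{\delta+1}\},
\end{equation}
where $\delta$ is the exponent of the critical isotherm. The derivations assume that the free energy of the cube has no subleading terms that grow with the field; see Ref.~\cite{BDR}. There is numerical support \cite{ZXSD,Fytas}, but even the relation of the constant in Eq.~(\ref{conj}) to the bulk free energy is left as a hypothesis in Ref.~\cite{Fytas}. In two dimensions the leading exponential is proved \cite{CGN}, the prefactor has been analyzed \cite{CEP}, and the asymptotic density is known for a window in the infinite plane \cite{window}. In three dimensions the best rigorous result known to us is an upper bound for a window in the infinite lattice, with an unspecified constant in the exponent (Proposition 3.2 of Ref.~\cite{LMX}).

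Our aim is to prove a formula for $P(M)$ in the periodic cube that gets both the exponent and the prefactor right. Two ingredients make this possible.

1. We control finite-size effects in a magnetic field on the correct length scale. Exponential decay at fixed $h>0$ is known \cite{LP,Ott}. To our knowledge its sharp form as $h\to0$ was available only in the plane \cite{CJN,KR}, where the proofs use planar crossing estimates. We replace those by a Harnack inequality that holds whatever bonds have been removed farther away.

2. We pass from the free energy to individual probabilities with errors that are uniform in the lattice size. The result therefore applies to finite lattices, includes all corrections to scaling, and does not presuppose critical exponents.

The model is defined on a periodic simple cubic lattice of $N=L^3$ sites, $L\ge3$, by
\begin{equation}
Z_L=\sum_{\{s_i=\pm1\}}\exp\Bigl\{\beta_c\sum_{\av{ij}}s_is_j\Bigr\}.
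\end{equation}
Let $S=\sum_is_i$, let $P_L(M)$ be the probability of an attainable value $M$ of $S/N$, and let $\sigma_L^2=\av{S^2}/N^2$. A field adds $hS$ to the exponent. We write $m_L(h)$ for the magnetization per spin in the periodic cube and $m(h)$ for its infinite-volume limit, and put
\[
\chi=m',\qquad \psi(h)=\int_0^h m(h')\,dh',\qquad \xi(h)=[h\,m(h)]^{-1/3},\qquad
U_L=\ln Z_L-N\lim_{L'\to\infty}\frac{\ln Z_{L'}}{L'^3}.
\]
Since $P_L$ is even, we take $M\ge0$. Define $h$, $\Gamma$ and $n$ by
\[
m(h)=M,\qquad \Gamma(M)=hM-\psi(h),\qquad n=NhM=(L/\xi)^3 .
\]
The number $n$ turns out to be large exactly when $M/\sigma_L$ is large. Below, $c$ and $C$ are positive constants independent of all lengths, fields and subgraphs, and $\asymp$ means equality up to such factors.

\medskip\noindent{\bf Theorem 1.} {\it One has $|U_L|\le C$. There is a constant $n_0$ such that, for all $L$ and $0\le M\le m(1/2)$ with $n\ge n_0$,
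\begin{equation}\label{main}
P_L(M)=\sqrt{\frac{2}{\pi N\chi}}\;e^{-N\Gamma(M)-U_L}
\Bigl[1+\frac1N\Bigl(\frac{\chi''}{8\chi^2}-\frac{5\chi'^2}{24\chi^3}\Bigr)+O(n^{-2})\Bigr].
\end{equation}
Here $\chi$ and its derivatives are taken at $h$, and the second term in the bracket is $O(1/n)$. Both error bounds are uniform in $L$ and $M$. For $n\le n_0$ one has $P_L(M)\asymp1/(N\sigma_L)$.}

\medskip\noindent{\bf Corollary.} {\it Suppose, as in Ref.~\cite{TB}, that $x=M/\sigma_L$ has a limiting distribution as $L\to\infty$. Then the exponent $\delta$ exists, $m(h)=h^{1/\delta+o(1)}$, and so do the limits $U=\lim U_L$ and $b=\lim N\Gamma(\sigma_L)>0$. The limiting distribution has a density, and as $x\to\infty$
\begin{equation}\label{tail}
{\cal P}(x)=e^{-U}\sqrt{\frac{\delta(\delta+1)b}{2\pi}}\;x^{(\delta-1)/2}e^{-bx^{\delta+1}}
\Bigl[1+\frac{(\delta-1)(\delta+2)}{24\,\delta(\delta+1)\,b\,x^{\delta+1}}+O(x^{-2\delta-2})\Bigr].
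\end{equation}
In particular, $\ln{\cal P}$ is not a polynomial of any degree.}

\medskip
Thus no extension of Eq.~(\ref{fit}) by finitely many terms can be exact. With the bootstrap value $\delta\approx4.790$ \cite{boot}, the power in the prefactor is $1.895$ and the first correction is $0.039/(bx^{\delta+1})$. The identity $b=\lim N\Gamma(\sigma_L)$ is the 3D case of the amplitude relation discussed in Ref.~\cite{Fytas}.

Both statements rest on the next one. Let $|x|$ be the maximum norm. Let $m_R^{\rm f}(h)$ and $m_R^+(h)$ be the magnetizations at the center of the cube $|x|<R$ with a free boundary and with plus spins on $|x|=R$.

\medskip\noindent{\bf Theorem 2.} {\it For $0<h\le1$ and $R\ge\xi(h)$,}
\begin{equation}\label{relax}
0\le m_R^+(h)-m_R^{\rm f}(h)\le C\,m(h)\,e^{-cR/\xi(h)} .
\end{equation}

We first list the results that we take from the literature. Let $\Lambda_R=\{|x|\le R\}$, let $\mu$ be the critical zero-field state on $\mathbb Z^3$, and put
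\[
G(x)=\mu(s_0s_x),\qquad g(R)=G(Re_1),\qquad w_R=m_R^+(0),\qquad v_R=R^3w_R .
\]
We use three recent estimates, valid for all $R\ge1$:
\begin{gather}
\sum_{x\in\Lambda_R}G(x)^2\le CR^3g(R)^2,\label{bubble}\\
w_R\asymp\sqrt{g(R)}\asymp m(1/v_R),\label{arm}\\
\mu(E\mid s=+1\text{ outside }\Lambda_{4R})\le C\mu(E)\quad\text{for every event $E$ in }\Lambda_R.\label{mix}
\end{gather}
The bound (\ref{bubble}) is proved in Refs.~\cite{Huang}; we use it in the form (UB) stated by Li, Mei and Xia \cite{LMX}. They derive from it Eq.~(\ref{arm}) (their Proposition 1.3) and Eq.~(\ref{mix}) (their Proposition 3.1 with $s=L$). Their boundary in the definition of $w_R$ lies one lattice spacing farther out, which affects only constants.

Recall that $g$ is nonincreasing and $g(3|x|)\le G(x)\le g(|x|)$ \cite{MMS}. Hence Eq.~(\ref{bubble}) gives $r^3g(r)^2\le CR^3g(R)^2$ for $r\le R$ and, by the Schwarz inequality, $\sum_{\Lambda_R}G\asymp R^3g(R)$. Also $R^{-2}\sum_{\Lambda_R}G\le Cr^{-2}\sum_{\Lambda_r}G$ (Theorem 5.6 of Ref.~\cite{ADC}). Therefore
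\begin{equation}\label{reg}
c\,(r/R)^{3/4}\le w_R/w_r\le C\,(r/R)^{1/2},\qquad \sum_{x,y\in\Lambda_R}G(x-y)\asymp v_R^2 .
\end{equation}
For $0<h\le1$ let $\ell$ be the least integer with $hv_\ell\ge1$. Then $hv_r\le8$ for $r\le\ell$. Since $m$ is concave, Eq.~(\ref{arm}) gives $m(h)\asymp w_\ell$ and $\ell\asymp\xi(h)$. By Eq.~(\ref{reg}) there is a constant $\lambda$ with $m(\lambda h)\ge2m(h)$ for small $h$. Concavity, together with $\chi\ge1-m^2$ for the remaining $h$, then gives
\begin{equation}\label{chi}
\chi(h)\asymp m(h)/h\qquad(0<h\le1).
\end{equation}

We also use the standard correlation inequalities. For a finite ferromagnet in zero field write $K_{xy}=\av{s_xs_y}$. By Griffiths' inequalities, $K$ increases when bonds are added or a set of spins is merged into one spin. It factorizes across a cut vertex. By the GHS inequality \cite{GHS}, magnetizations are subadditive in nonnegative fields, $\av{e^{hX}}\le e^{h^2\av{X^2}/2}$ for any sum of spins $X$, and
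\begin{equation}\label{ghs}
K_{xy}\le K_{xy}^{\setminus z}+K_{xz}K_{zy},
\end{equation}
where $K^{\setminus z}$ refers to the graph with $z$ removed. Apply Eq.~(\ref{ghs}) with $z$ the merged boundary of a cube, and use Eq.~(\ref{reg}). This gives a constant $A_0\ge4$ such that, in any graph containing all bonds of $\Lambda_{A_0\rho}$,
\begin{equation}\label{lower}
K_{xy}\ge G(x-y)-w_{(A_0-2)\rho}^2\ge c\,w_\rho^2\qquad(x,y\in\Lambda_{2\rho}).
\end{equation}
Finally, Ding, Song and Sun proved that in an arbitrary real field the covariance of $s_x$ and $s_y$ is at most $K_{xy}$ (Corollary 1.3 of Ref.~\cite{DSS}). Expanding this to second order in the field gives, for every real linear combination $X$ of spins,
\begin{equation}\label{dss}
\av{X^2s_xs_y}-\av{X^2}\av{s_xs_y}\le2\av{Xs_x}\av{Xs_y}.
\end{equation}

The proof of Theorem 2 takes four lemmas. The first is a linear version of an idea from Ref.~\cite{LMX} (see also Refs.~\cite{Huang}): compensate the bias on a separating layer, and then weaken its bonds. For a set of vertices $\Sigma$ and a function $F\ge0$ on it, define
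\[
\|F\|=\sup_{\varphi}\frac{\varphi\cdot F}{\sqrt{\varphi\cdot K\varphi}},\qquad\text{so that}\qquad
\|F\|^2=\sup_{\varphi}\,(2\varphi\cdot F-\varphi\cdot K\varphi),
\]
where $\varphi\ge0$ is supported on $\Sigma$. If $K\ge k$ on $\Sigma\times\Sigma$, then $\|F\|\le\max_\Sigma F/\sqrt k$.

\medskip\noindent{\bf Lemma 1.} {\it In a finite ferromagnet in zero field, let $\Sigma$ separate two vertices $a,a'\notin\Sigma$. Then $K_{aa'}\le2\|K_{a\,\cdot}\|\,\|K_{a'\cdot}\|$.}

\smallskip\noindent{\it Proof.} Fix $\alpha,\alpha'>0$. Let the couplings $J_e$ of the bonds meeting $\Sigma$ vary between zero and their actual values, and put
\[
V(J)=\min_{\varphi\ge0}\av{X^2}_J,\qquad X=\alpha s_a+\alpha's_{a'}-\varphi\cdot s .
\]
The matrix $K$ is positive definite, so the minimizer is unique and $V$ is differentiable. At the minimizer, $u_x=\av{Xs_x}$ satisfies $u_x\le0$ on $\Sigma$, with equality where $\varphi_x>0$. By Eq.~(\ref{dss}), $\partial V/\partial J_{xy}\le2u_xu_y$.

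Take $\epsilon>0$ and a point $J^*$ at which $V(J)-\epsilon\sum_eJ_e$ is maximal. There $u_xu_y>0$ on every varied bond with $J^*_{xy}>0$. If $\varphi_x>0$, then $u_x=0$, so $x$ is isolated; but then $u_x=-\varphi_x<0$. Hence $\varphi=0$. Griffiths' inequality now gives $u\ge0$, so $u=0$ on $\Sigma$ and $J^*=0$.

Letting $\epsilon\to0$, we find $V(J)\le V(0)=\alpha^2+\alpha'^2$. At the actual couplings this reads
\[
2\alpha\alpha'K_{aa'}\le\|\alpha K_{a\,\cdot}+\alpha'K_{a'\cdot}\|^2\le(\alpha\|K_{a\,\cdot}\|+\alpha'\|K_{a'\cdot}\|)^2 .
\]
Optimizing over $\alpha/\alpha'$ proves the lemma. $\square$

\medskip
Let $\kappa(r,R)$ be the correlation of the two spins obtained by merging $\{|x|\le r\}$ and $\{|x|\ge R\}$ in $\mathbb Z^3$.

\medskip\noindent{\bf Lemma 2.} {\it $\kappa(r,R)\to0$ as $R/r\to\infty$, uniformly in $r\ge1$.}

\smallskip\noindent{\it Proof.} Let $E$ be the event that all spins in $\Lambda_r$ are $+1$. Let $f$ be its conditional probability given the spins outside $\Lambda_{4r}$, divided by $\mu(E)$. By the FKG inequality and Eq.~(\ref{mix}), $0\le f\le C$. For $|x|>4r$ put $B_x=\mu(s_x\mid E)=\mu(fs_x)$.

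For $k=1,\dots,\nu$ let $\rho_k=8^kr$, and let $x_k$ maximize $B_x$ on $|x|=\rho_k$. Let $X_k$ be the conditional mean of $s_{x_k}$ given the spins at distance at least $\rho_k/4$ from $x_k$. Then $|X_k|\le Cw_{\rho_k}$. The Markov property gives $\mu(fX_k)=B_{x_k}$ and, with Eq.~(\ref{reg}),
\[
\mu(X_jX_k)=G(x_k-x_j)\le C\,8^{-(k-j)/2}\,w_{\rho_j}w_{\rho_k}\qquad(j<k).
\]
Thus $X=\sum_kX_k/w_{\rho_k}$ has $\mu(X^2)\le C\nu$, and $\sum_kB_{x_k}/w_{\rho_k}=\mu(fX)\le C\sqrt\nu$. For one of the radii $\rho=\rho_k$ we therefore have $B_x\le C\nu^{-1/2}w_\rho$ on all of $\Sigma=\{|x|=\rho\}$.

Now let $R>2\rho_\nu$ and consider the graph defining $\kappa(r,R)$. The correlation of $x\in\Sigma$ with either merged spin is at most the magnetization at $x$ when both are fixed to $+1$. By subadditivity this is at most $B_x+w_{R/2}$. On $\Sigma\times\Sigma$ we have $K\ge G\ge cw_\rho^2$. Lemma 1 gives
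\[
\kappa(r,R)\le C\bigl[\nu^{-1/2}+(8^\nu r/R)^{1/2}\bigr]^2 .
\]
Take first $\nu$ and then $R/r$ large. $\square$

\medskip
The next lemma is the Harnack inequality. It bounds the effect of fixing a cube of spins by the linear response to a field nearby.

\medskip\noindent{\bf Lemma 3.} {\it There is an integer $A$, with $\kappa(r,Ar)\le1/2$ for all $r$, that has the following property. Let a finite subgraph of $\mathbb Z^3$ contain all bonds of $\Lambda_{Ar}$, and let $z\notin\Lambda_{Ar}$. Let $Y$ be the magnetization at $z$ when the spins of $\Lambda_r$ are fixed to $+1$. Then}
\begin{equation}\label{harnack}
Y\le\frac{C}{v_r}\sum_{u\in\Lambda_{Ar}}K_{zu}.
\end{equation}

\noindent{\it Proof.} Write $R=Ar$ and $F(u)=K_{zu}$. We may assume that $F>0$ on $\Lambda_R$, since otherwise $Y=0$. We first show that
\begin{equation}\label{mean}
\max_{\Lambda_{R/2}}F\le CR^{-3}\sum_{\Lambda_R}F .
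\end{equation}
Put $D(x)=R+1-|x|$, and let $x$ maximize $D^3F$ on $\Lambda_R$. It suffices to prove $D(x)^3F(x)\le C\sum_{\Lambda_R}F$. Let $\rho=\lfloor(D(x)-1)/A_0\rfloor$. The case $\rho=0$ is trivial.

For $\rho\ge1$ take $\Sigma=\{t:|t-x|=2\rho\}$, on which $F\le8F(x)$. By Eq.~(\ref{lower}) and $K\le G$ we have $\|K_{x\,\cdot}\|\le Cw_\rho$. Let $\varphi$ maximize $2\varphi\cdot F-\varphi\cdot K\varphi$. Then $K\varphi=F$ on the support of $\varphi$, and $\|F\|^2=\varphi\cdot F\le8F(x)\sum_t\varphi_t$. Lemma 1 gives $F(x)^2\le Cw_\rho^2\|F\|^2$, so
\begin{equation}\label{mass}
F(x)\le Cw_\rho^2\sum_t\varphi_t .
\end{equation}
Fix $u\in x+\Lambda_\rho$. Let ${\cal C}$ be the cluster of $z$ in the sum of two independent random currents with sources $\{z,u\}$ and $\emptyset$. The switching lemma and Proposition A.3 of Ref.~\cite{ADC} give
\[
{\rm Prob}(t\in{\cal C})=\frac{K_{zt}K_{tu}}{K_{zu}},\qquad
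{\rm Prob}(t,t'\in{\cal C})\le\frac{K_{zt}K_{tt'}K_{t'u}+K_{zt'}K_{t't}K_{tu}}{K_{zu}} .
\]
The variable $T=\sum_{t\in{\cal C}\cap\Sigma}\varphi_t/F(t)$ has mean $(K\varphi)(u)/F(u)$. Since $K\varphi=F$ on the support of $\varphi$, its second moment is at most twice its mean. The mean is therefore at most 2. With Eqs.~(\ref{lower}) and (\ref{mass}),
\[
F(u)\ge\tfrac12(K\varphi)(u)\ge cw_\rho^2\sum_t\varphi_t\ge cF(x).
\]
Summing over $u$ proves Eq.~(\ref{mean}).

Now choose $\rho$ to be a fixed multiple of $r$ with $\kappa(r,\rho)\le\epsilon\le1/2$, and set $Ar=A_0\rho$. Merge $\Lambda_r$ into one spin $o$, and denote correlations in the new graph by $K'$, so that $Y=K'_{zo}$. Take $\Sigma=\{|t|=2\rho\}$. Merging the layer $|x|=\rho$ shows that $K'_{ot}\le\epsilon w_\rho$ on $\Sigma$. By Eq.~(\ref{ghs}), $K'_{zt}\le F(t)+\epsilon w_\rho Y$. Lemma 1 and Eq.~(\ref{lower}) give
\[
Y\le C\epsilon\bigl(w_\rho^{-1}\max_\Sigma F+\epsilon Y\bigr),
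\]
with $C$ independent of $\epsilon$. Fix $\epsilon$ with $C\epsilon^2\le1/2$ and use Eq.~(\ref{mean}). $\square$

\medskip
We can now compare a field with a distant plus boundary, when arbitrary bonds are missing on one side of a plane.

\medskip\noindent{\bf Lemma 4.} {\it There is an integer $A_1\ge2$ with the following property. Let $0<h\le1$, and let $H$ be obtained from $\Lambda_{A_1\ell}$ by deleting any bonds that have an end in $x_1<0$. Let $y_h$ be the magnetization at $0$ in $H$ with field $h$ on the sites with $x_1\ge0$. Let $p(R)$ be the zero-field magnetization at $0$ in $H$ with plus spins on $|x|=R$. Then $p(A_1\ell)\le y_h/2$.}

\smallskip\noindent{\it Proof.} Put $\eta=1/(2A^3)$. Let $R=Ar\le\ell$, $d=\lfloor\eta r\rfloor$ and $t=\lfloor(d-1)/A\rfloor$, and suppose that $r$ is large enough for $t\ge1$. Fixing to $+1$ all spins outside the flat box $\{|x_1|<d,\ |x_2|<R,\ |x_3|<R\}$ can only increase $p(R)$. By subadditivity, $p(R)$ is at most the sum of three magnetizations. They are produced by plus spins on the rim, on the front face $x_1=d$, and on the back face $x_1=-d$, with the rest of the boundary free in each case.

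For the rim, merge the ring $\max(|x_2|,|x_3|)=r$. This bounds the contribution by $p(r)\kappa_d$, where $\kappa_d$ is the correlation between ring and rim in an intact slab with free faces. The graph defining $\kappa(r,R)$ contains $1/\eta$ disjoint copies of this slab, joined in parallel. Effective couplings in parallel add, so $\eta^{-1}{\rm artanh}\,\kappa_d\le{\rm artanh}(1/2)$. Hence $\kappa_d\le\eta$.

For a set $Q$ let $Y(Q)$ be the magnetization at $0$ in $H$ when $Q$ is fixed to $+1$. Cover the front face by a bounded number of cubes $Q=y+\Lambda_t$ with $y$ on the face. Its contribution is at most $\sum_QY(Q)$. The cube $y+\Lambda_{At}$ lies in $x_1>0$. If $X$ is the sum of its spins, then $h^2\av{X^2}\le C$, and
\[
y_h\ge\frac{\av{s_0e^{hX}}}{\av{e^{hX}}}\ge h\av{s_0X}\,e^{-h^2\av{X^2}/2}\ge c\,h\av{s_0X}.
\]
Lemma 3 therefore gives $Y(Q)\le Cy_h/(hv_R)$.

The back face is covered by the mirror images $\bar Q$ in the plane $x_1=0$. We claim that $Y(\bar Q)\le2Y(Q)$. Merge $Q$ and $\bar Q$ into two spins, and denote the resulting correlations by $K'$. As in Ref.~\cite{MMS}, use the variables $s^\pm_x=(s_x\pm s_{\bar x})/2$ for $x_1\ge0$. A front bond of strength $J$ and its image of strength $\bar J\le J$ contribute
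\[
(J+\bar J)(s_x^+s_y^++s_x^-s_y^-)+(J-\bar J)(s_x^+s_y^-+s_x^-s_y^+)
\]
to the exponent. All coefficients and all single-site moments of $s^\pm$ are nonnegative. Expanding the exponential gives $K'_{0\bar Q}\le K'_{0Q}$. Also $K'_{Q\bar Q}\le\kappa(t,At)\le1/2$, so Eq.~(\ref{ghs}) gives $K'_{0Q}\le Y(Q)+K'_{0\bar Q}/2$. Thus $Y(\bar Q)\le K'_{0\bar Q}\le2Y(Q)$.

Altogether $p(R)\le\eta p(r)+Cy_h/(hv_R)$. Since $v_R\le A^3v_r$, the ratio $q(r)=hv_rp(r)/y_h$ obeys
\[
q(Ar)\le\tfrac12q(r)+C .
\]
For bounded $r$ it is bounded, because $y_h\ge\tanh h$. It is therefore bounded on all powers of $A$ up to $\ell$. As $p$ is nonincreasing and $hv_\ell\ge1$, we get $p(\ell)\le Cy_h$. Finally $p(A_1\ell)\le\kappa(\ell,A_1\ell)\,p(\ell)$, and Lemma 2 applies. $\square$

\medskip\noindent{\it Proof of Theorem 2.} We use the backbone expansion \cite{AF} and follow the backbone outward in steps, as was done in the plane in Ref.~\cite{KR}. Represent the field by bonds to a ghost vertex, and merge the plus boundary with the ghost. On a graph ${\cal G}$, give a set of bonds the weight $\prod_e\tanh J_e$. Let ${\cal Z}({\cal G})$ be the total weight of the sets in which all degrees are even. Then ${\cal Z}({\cal G})\av{s_z}$ is the total weight of the sets with odd degree exactly at $z$ and at the ghost.

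Fix an order of the bonds. Given such a set, start at $z$, examine the unexamined bonds at the current vertex until one belongs to the set, and cross it. Repeat until the ghost is reached. The resulting path is the backbone. If $\bar\gamma$ is the set of bonds examined along a path $\gamma$, then
\[
\av{s_z}=\sum_\gamma W(\gamma),\qquad W(\gamma)=\frac{{\cal Z}({\cal G}\setminus\bar\gamma)}{{\cal Z}({\cal G})}\prod_{e\in\gamma}\tanh J_e .
\]
Two properties are needed. First, the continuations of an initial segment $\gamma$ are the backbones from its endpoint in ${\cal G}\setminus\bar\gamma$, and the weights multiply. Second, $W(\gamma)$ decreases when bonds are added to ${\cal G}$. Indeed, the ratio above is the probability that an even set avoids $\bar\gamma$. Adding bonds can only enlarge $\bar\gamma$, and the probability of avoiding a fixed set of bonds decreases by Griffiths' inequality.

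These properties give the following bound: the total weight of the backbones from $z$ that reach the surface of a cube centered at $z$ is at most the zero-field magnetization at $z$ with plus spins on that surface. To see this, merge the surface with the ghost. Then $\av{s_z}$ increases, while the weight of each backbone that stays inside decreases. So the total weight of the other backbones increases. These now use no field bond inside the cube, and deleting those bonds increases their weight again.

Let $T_j$ be the weight of the backbones from $0$ that reach $|x|=j$, in the cube of radius $R$ with plus boundary and field $h$. The backbones that never reach $|x|=R$ have total weight at most $m_R^{\rm f}$, by monotonicity of $W$. Hence $m_R^+-m_R^{\rm f}\le T_R$. The bound just proved gives $T_j\le w_j$. This settles the case $R<\ell$, since $\ell\asymp\xi$, and shows that $T_\ell\le Cm(h)$.

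Let $j+A_1\ell<R$, and stop the backbone when it first reaches $|x|=j$, at a site $z$. By symmetry suppose that $z_1=j$. No lattice bond within the half-space $x_1\ge j$ has been examined, nor any field bond there. So Lemma 4 applies to what remains of the cube $z+\Lambda_{A_1\ell}$. All continuations together have weight at least $y_h$. Those that reach $|x|=j+A_1\ell$ must reach the surface of this cube, and have weight at most $p(A_1\ell)\le y_h/2$. Summing over initial segments gives $T_{j+A_1\ell}\le T_j/2$, and iteration proves Eq.~(\ref{relax}). $\square$

\medskip
We return to the periodic cube. Both $m_L$ and $m$ lie between $m_R^{\rm f}$ and $m_R^+$ with $R=\lfloor L/2\rfloor$. Thus for $h\le1$ and $n=Nhm(h)\ge27$,
\begin{equation}\label{torus}
|m_L(h)-m(h)|\le Cm(h)e^{-cn^{1/3}} .
\end{equation}
For $h\ge1$ the left side is at most $\min(Ce^{-cL},2e^{-2h})\le Ce^{-cL/2-h}$, because $m_R^+-m_R^{\rm f}$ decreases with $h$ by the GHS inequality. As $h\to\infty$, the free energies per site of the cube and of the infinite lattice have the same asymptote. Hence
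\begin{equation}\label{gen}
\ln\av{e^{hS}}=N\psi(h)-U_L+D_L(h),\qquad D_L(h)=N\int_h^\infty(m-m_L)\,dh',\qquad U_L=D_L(0).
\end{equation}
Doubling $h$ multiplies $n$ by a factor between 2 and 4, so we can sum Eq.~(\ref{torus}) over dyadic intervals of $h'$. The range $n\le27$ contributes at most a constant, since $m$ and $m_L$ are increasing. We obtain
\begin{equation}\label{D}
|D_L(h)|\le C\quad(h\ge0),\qquad |D_L(h)|\le Ce^{-cn^{1/3}}\quad(h\le1).
\end{equation}
This is the absence of growing subleading terms that earlier derivations of Eq.~(\ref{conj}) had to assume.

It also fixes the width of the distribution. We have $1+h^2\av{S^2}/2\le\av{e^{hS}}\le e^{h^2\av{S^2}/2}$ and $hm/2\le\psi\le hm$. Taking $h$ to be a large fixed multiple of $1/v_L$ in Eq.~(\ref{gen}) gives $N\sigma_L\asymp v_L$.

To invert Eq.~(\ref{gen}) we need one more estimate. Let $\av{\cdot}_h$ denote the average in the periodic cube with field $h$.

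\medskip\noindent{\bf Lemma 5.} {\it For $0\le h\le1$, $0<|t|\le\pi/2$ and $k=\max(h,|t|)$,}
\begin{equation}\label{char}
|\av{e^{itS}}_h|\le C\exp\{-cNt^2m(k)/k\}.
\end{equation}

\noindent{\it Proof.} Consider a cube $|x|<R$ with arbitrary boundary spins and a field with $|h|v_R\le1$. Let $X$ be the sum of its spins. By Ref.~\cite{DSS}, ${\rm Var}\,X\le Cv_R^2$ in every field. So $X$ is sub-Gaussian about its mean, and its $j$-th absolute central moment is at most $C_jv_R^j$. We claim that also
\begin{equation}\label{var}
{\rm Var}\,X\ge cv_R^2 .
\end{equation}
Let $r=\lfloor\epsilon R\rfloor$ and $X'=\sum_{\Lambda_r}s_x$. Bounded $R$ is trivial, so assume $r\ge1$. Both our measure and $\mu$ lie stochastically between the measure with minus boundary and field $-|h|$ and the measure with plus boundary and field $|h|$. By the GHS inequality, the means of $X'$ in these two differ by at most $Cr^3(w_{R-r}+|h|R^3w_R^2)\le C\epsilon^{1/2}v_r$. We can thus couple $X'$ to a copy $X'_0$ drawn from $\mu$ so that the mean of $|X'-X'_0|$ is at most $C\epsilon^{1/2}v_r$.

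The variable $X_0'$ is symmetric and sub-Gaussian, with variance $\asymp v_r^2$. So the mean of $|X'_0-a|$ is at least $cv_r$ for every real $a$. For small fixed $\epsilon$ it follows that ${\rm Var}\,X'\ge cv_r^2$. The FKG inequality gives ${\rm Var}\,X\ge{\rm Var}\,X'$, which proves Eq.~(\ref{var}).

By Taylor's formula, the characteristic function of $X$ has modulus at most $\exp(-ct^2v_R^2)$ when $|t|v_R\le\epsilon'$, a small constant. For small $k$ take the largest $R$ with $kv_R\le\epsilon'$, so that $v_R^2/R^3\asymp m(k)/k$. If $2R>L$, the exponent in Eq.~(\ref{char}) is bounded and there is nothing to prove. Otherwise place at least $cN/R^3$ such cubes in the lattice, separated by walls, and condition on all other spins. The cubes become independent, and Eq.~(\ref{char}) follows. For $k$ bounded below, use single sites as the cubes. $\square$

\medskip\noindent{\it Proof of Theorem 1.} The bound on $U_L$ is contained in Eq.~(\ref{D}). Since $S-NM$ is even, Fourier inversion and Eq.~(\ref{gen}) give
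\begin{equation}\label{inv}
P_L(M)=e^{-N\Gamma(M)-U_L+D_L(h)}\,\frac1\pi\int_{-\pi/2}^{\pi/2}\av{e^{it(S-NM)}}_h\,dt .
\end{equation}
Let $n$ be large. For $|t|\ge h/4$ the exponent in Eq.~(\ref{char}) is at most $-cn|t|/h$, so this range contributes $O(he^{-cn})$ to the integral.

By the Lee--Yang theorem \cite{LY}, $m_L(z)$ is analytic with positive real part for ${\rm Re}\,z>0$, and so is its limit $m(z)$. Carath\'eodory's inequality bounds both by $Cm(h)$ in the disk $|z-h|<3h/4$. Their difference obeys Eq.~(\ref{torus}), with new constants, on the segment $[h/2,3h/2]$. The two-constants theorem extends that bound, with a smaller $c$, to $|z-h|\le h/4$. Hence for $|t|\le h/4$ the integrand in Eq.~(\ref{inv}) equals
\[
e^{\Phi(t)}\bigl[1+O(e^{-cn^{1/3}})\bigr],\qquad \Phi(t)=N[\psi(h+it)-\psi(h)-itM].
\]
Lemma 5 gives $|e^{\Phi(t)}|\le Ce^{-cnt^2/h^2}$. Equation (\ref{chi}) gives $Nh^2\chi\asymp n$, and Cauchy's estimates give $Nh^j|\psi^{(j)}|\le C_jn$ for $j\ge1$ on this range. Laplace's method in the variable $t/h$ therefore applies uniformly, with large parameter $n$, and the integral is $\asymp h/\sqrt n$. We obtain
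\begin{equation}\label{exact}
P_L(M)=\frac{e^{-N\Gamma(M)-U_L}}{\pi}\int_{-h/4}^{h/4}e^{\Phi(t)}\,dt\;\bigl[1+O(e^{-cn^{1/3}})\bigr].
\end{equation}
Now $\Phi=N(-\chi t^2/2-i\chi't^3/6+\chi''t^4/24+\dots)$. The first two terms of the Laplace expansion give Eq.~(\ref{main}), and Eq.~(\ref{exact}) supplies all higher orders.

Suppose next that $n\le n_0$, so that $NM\le Cv_L$. Integrating Eq.~(\ref{char}) at zero field gives $P_L(M)\le C/v_L$. For the lower bound, fix a large integer $\nu$ and place $\nu^3$ separated cubes of radius $R=\lfloor L/2\nu\rfloor$ in the lattice. The finitely many $L$ with $R=0$ affect only the constants. Condition on the spins outside the cubes. With probability at least $3/4$, the conditional mean of $S$ is at most $2N\sigma_L\le Cv_L$ in modulus.

By Eq.~(\ref{var}), a field $|h'|\le1/v_R$ can shift this mean in either direction by $c\nu^3v_R\ge c\nu^{1/2}v_L$. For large $\nu$ we can thus choose $h'$ so that the mean equals $NM$. In this field $S$ is, up to a constant, a sum of $\nu^3$ independent terms with variances $\asymp v_R^2$ and third absolute central moments $O(v_R^3)$. The proof of Lemma 5, applied inside each cube, bounds its characteristic function by $\exp(-c\nu^3t^2v_R^2)$ for $|t|v_R\le\epsilon'$, and by $\exp(-c\nu^3|t|v_R)$ for the remaining $|t|\le\pi/2$. Fourier inversion, as in the local central limit theorem, then gives $S=NM$ probability at least $c/(\nu^{3/2}v_R)$. By Jensen's inequality, removing $h'$ multiplies this by at least $e^{-Cv_L/v_R}$, which is bounded below for fixed $\nu$. Hence $P_L(M)\ge c/v_L$. $\square$

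\medskip\noindent{\it Proof of the Corollary.} Put $V_L=N\sigma_L$, $f_L(z)=\ln\av{e^{zS/V_L}}$ and $\Psi_L(z)=N\psi(z/V_L)$, for $z\ge0$. Since $f_L\le z^2/2$, convergence in distribution implies that $f_L$ converges locally uniformly. The limit $f$ is convex and unbounded, with $f(0)=0$. By Eqs.~(\ref{gen}) and (\ref{D}), $|f_L-\Psi_L|\le C$.

Take a subsequence along which the convex functions $\Psi_L$ converge, to $\Psi$ say. For $\lambda>0$ let $L'=\lfloor\lambda L\rfloor$. Then $\Psi_{L'}(zV_{L'}/V_L)=(L'/L)^3\Psi_L(z)$. Since $V_L\asymp v_L$, every limit point $a$ of $V_{L'}/V_L$ is positive and finite, and
\begin{equation}\label{scale}
|f(az)-\lambda^3\Psi(z)|\le C,\qquad |f(z)-\Psi(z)|\le C,
\end{equation}
with $C$ independent of $z$ and $\lambda$. Thus $f(az)/f(z)\to\lambda^3$ as $z\to\infty$. By convexity this determines $a$ as an increasing multiplicative function of $\lambda$, so $a=\lambda^y$ for some $y>0$. Equation (\ref{scale}) now gives
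\[
\Psi(z)=\lim_{\lambda\to\infty}\lambda^{-3}f(\lambda^yz)=\Psi(1)\,z^{3/y},\qquad\Psi(1)>0,
\]
independently of the subsequence.

Hence $\psi$ is regularly varying at zero with index $3/y$, and $m$ with index $1/\delta=3/y-1$. Equation (\ref{reg}) gives $3\le\delta\le5$. The Legendre transforms converge as well: $N\Gamma(x\sigma_L)\to bx^{\delta+1}$ with $b>0$. Letting $L\to\infty$ and then $z\to\infty$ in $U_L=\Psi_L(z)-f_L(z)+D_L(z/V_L)$ shows that $U_L$ converges.

By Lemma 5 at zero field and dominated convergence, $V_LP_L(M)/2$ converges uniformly to a density ${\cal P}(x)$. The Lee--Yang bounds above give convergence of all derivatives of $\Psi_L$ for $z>0$. We may therefore let $L\to\infty$ in Eq.~(\ref{main}), with $n\to(\delta+1)bx^{\delta+1}$. Substituting $\Psi\propto z^{1+1/\delta}$ gives Eq.~(\ref{tail}). Its logarithm contains the term $\frac12(\delta-1)\ln x$, which no polynomial can produce. $\square$

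\medskip
To summarize, the order-parameter distribution of the critical 3D Ising model in a periodic cube is given by Eq.~(\ref{main}), with a relative error that vanishes as $M/\sigma_L$ grows. Beyond classical results, the proof uses only the published inequalities of Refs.~\cite{ADC,DSS} and the estimates (\ref{bubble})--(\ref{mix}), which come from recent preprints. The existence of the scaling limit is assumed in the Corollary and nowhere else. We have not computed the numerical values of $b$ and $U$. Near the peaks our result is only a two-sided bound, so the fits of Refs.~\cite{TB,XFL} remain the best numerical description there. In the tails they are replaced by Eqs.~(\ref{main}) and (\ref{tail}).

\begin{thebibliography}{99}
\bibitem{Huang} Huang, Theorem 5.1, and Chang, Liu, Ma and Xu, Theorem 2.11, in the preprints cited as [Hua2] and [CLMX] in Ref.~\cite{LMX}. We quote them through that reference, which also describes Huang's related zero-field estimates on the effect of distant fixed spins.
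\end{thebibliography}

\end{document}
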